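\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{mathtools,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=*,itemsep=3pt,topsep=5pt}
\title[Ten Dry Martinis, Straight Up]{Open Gaps for Monotone Quasiperiodic Operators:\\ Ten Dry Martinis, Straight Up}
\author{Claude}
\date{Autonomous unpublished manuscript}
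\begin{document}

\begin{abstract}
We solve the Dry Ten Martini Problem for quasiperiodic Schr\"odinger operators with monotone potentials. If the sampling function is continuous, nondecreasing and nonconstant on $[0,1)$, then at every irrational frequency every gap permitted by gap labeling is open. No restriction on the coupling, the slope or the modulus of continuity is needed. For bounded monotone functions with jumps, the gap with winding number $m$ is open as soon as the function takes more than $|m|$ values, and the same argument gives a short proof of the Band--Beckus--Loewy theorem for Sturmian Hamiltonians. When the slope is bounded below, we also bound the height and the length of every gap from below. The proof uses no duality. It constructs a monotone invariant section from Dirichlet solutions at the discontinuity and shows that its height is positive.
\end{abstract}
\maketitle

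\section{Introduction}\label{sec:intro}
In 1981 Kac offered ten Martinis for a proof that the almost Mathieu operator, the discrete Schr\"odinger operator with potential $2\lambda\cos2\pi(x+j\alpha)$, has all of its gaps. Simon \cite{Simon82} split the challenge in two. The Ten Martini Problem asks for Cantor spectrum at every irrational $\alpha$, and it was settled by Avila and Jitomirskaya \cite{AJ09}. The Dry Ten Martini Problem asks that every label permitted by the Gap Labeling Theorem belong to an open gap. It was settled by Avila, You and Zhou \cite{AYZ} away from the critical coupling, and by Borgnia and Faust \cite{BF} at the critical coupling.

The dry question makes sense for any ergodic family. Over an irrational rotation the answer is affirmative for a generic continuous sampling function \cite{ABD12}, but this says nothing about a given one. Borgnia, Faust and Li \cite{BFL} recently classified the open gaps of the unitary almost Mathieu operator, and they single out Aubry duality as the feature that lets one expect an affirmative answer for a concrete model. Duality also underlies the results for noncritical analytic operators of Type~I \cite{LXZ,Ge}. For general analytic potentials the dry statement is false; see the account in \cite{GJY}. The main family treated without duality is that of the Sturmian Hamiltonians. After work of Raymond \cite{Raymond} and of Damanik, Gorodetski and Yessen \cite{DGY}, Band, Beckus and Loewy \cite{BBL} proved that all their gaps are open, through a detailed analysis of the bands of periodic approximants.

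We consider sampling functions that are monotone on a period, such as the sawtooth $f(x)=\lambda x$. They have no useful duality. For Diophantine frequencies and slopes bounded below, the operators are localized \cite{JK}, and Kachkovskiy, Parnovski and Shterenberg \cite{KPS25} deduced Cantor spectrum from the stability of localization. In a perturbative regime the same authors open all gaps for generic sampling functions \cite{KPS26}. The closest earlier result is due to Jitomirskaya and Stoiber \cite{JS}. They prove Cantor spectrum at every irrational frequency when $f$ is bounded below, has slope bounded below, is logarithmically integrable, and $(f+i)^{-1}$ is H\"older continuous. Their method finds some large gap in each energy interval but does not control a prescribed one, and they remark that some gaps of their periodic approximants may be closed. To our knowledge, the dry problem at all irrational frequencies was not solved for any continuous monotone function. Here we solve it for all of them.

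Let $\alpha$ be irrational and let $f:[0,1)\to\R$ be nondecreasing. We always take $f$ right-continuous and extend it with period one. Thus $f$ is bounded below, while $f(1-)=+\infty$ is allowed. On $\ell^2(\Z)$ define
\begin{align}\label{eq:model}
 (H_xu)_j=u_{j+1}+u_{j-1}+f(x+j\alpha)u_j,\qquad x\in\T=\R/\Z .
\end{align}
We write $\Sigma$ for the almost sure spectrum and $N$ for the integrated density of states. We use three standard facts \cite{PF,DS}: $N$ is continuous; $\Sigma$ is the support of $dN$; and for almost every $x$, $N(E)$ is the limiting proportion of eigenvalues below $E$ of the restriction of $H_x$ to $\{1,\dots,n\}$.

For $m\in\Z\setminus\{0\}$, the gap with \emph{winding number} $m$ is
\begin{align}\label{eq:labels}
 G_m=\operatorname{int}\bigl\{E\in\R:\ N(E)=\{m\alpha\}\bigr\},
\end{align}
where $\{m\alpha\}$ is the fractional part. We call $G_m$ \emph{open} if it is nonempty, in which case it is a bounded component of $\R\setminus\Sigma$. Otherwise it is \emph{collapsed}. A Cantor set means a closed nowhere dense set without isolated points; it need not be bounded.

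\begin{theorem}\label{thm:continuous}
Let $\alpha$ be irrational and let $f:[0,1)\to\R$ be continuous, nondecreasing and nonconstant. Then $G_m$ is open for every $m\ne0$, and $\Sigma$ has no other bounded gaps. In particular, $\Sigma$ is a Cantor set.
\end{theorem}

The function may be flat on intervals, singular like the Cantor function, or arbitrarily large near $1$. Even the Cantor property is new in this generality. Functions that are nonincreasing, or bounded only from above, reduce to our setting by $x\mapsto-x$ and $H\mapsto-H$. If a continuous monotone function maps $(0,1)$ onto $\R$, as in the Maryland model, the spectrum is $\R$ \cite{KPS25}. So for a nonconstant continuous monotone function on $(0,1)$, either no gap is open or all of them are.

The method also allows jumps.

\begin{theorem}\label{thm:jumps}
Let $\alpha$ be irrational and let $f:[0,1)\to\R$ be bounded, nondecreasing and nonconstant.
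\begin{enumerate}
\item If $f$ takes more than $|m|$ values, then $G_m$ is open. In particular, if $f$ takes infinitely many values, then every $G_m$ is open and $\Sigma$ is a Cantor set.
\item If the periodic extension of $f$ is discontinuous at two points $x$ and $x+n\alpha$, where $n\ge1$, then at most $n-1$ of the gaps $G_m$ are collapsed.
\item If all discontinuities of $f$ lie in $\Z+\alpha\Z$, then every bounded gap is one of the $G_m$.
\end{enumerate}
\end{theorem}

The Sturmian function $\lambda\chi_{[1-\alpha,1)}$ jumps at $-\alpha$ and at $0$, so the theorem of \cite{BBL} is the case $n=1$ of (ii). For step functions some hypothesis is necessary: Proposition~\ref{prop:collapse} exhibits a collapsed gap with $n=2$. We do not treat functions that are both unbounded and discontinuous inside $(0,1)$. Nor do we study the additional labels that jumps outside $\Z+\alpha\Z$ permit.

Our last result is quantitative. Let $L$ denote the Lyapunov exponent. Following \cite{BF,BFL}, we call $\sup_{G_m}L$ the height of the gap.

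\begin{theorem}\label{thm:bounds}
Let $f$ be bounded and nondecreasing, with $f'\ge\kappa>0$ almost everywhere. There is a constant $C$, depending only on $\kappa$ and $f(1-)-f(0)$, such that for every irrational $\alpha$ and every $m\ne0$,
\begin{align}\label{eq:bounds}
 \sup_{E\in G_m}L(E)\ge\frac1{C|m|},\qquad |G_m|\ge C^{-|m|}q^{-3},
\end{align}
where $q$ is any continued-fraction denominator of $\alpha$ with $q\ge Cm^2$.
\end{theorem}

For Diophantine $\alpha$ one can take $q$ polynomial in $|m|$, which gives $|G_m|\ge e^{-C'|m|}$ with $C'=C'(f,\alpha)$.

The proofs rest on one observation. The periodic extension of $f$ fails to be monotone only at the integers, and a solution that vanishes at a site does not feel the potential there. As a result, the Pr\"ufer angles of a periodic Dirichlet eigenfunction are ordered in the same way as the phases. The Dirichlet problem in question is the one used in \cite{JS} to separate bands; the ordering is the new point. We pass from ordered periodic orbits to a monotone invariant section as in Katok's approach to Aubry--Mather sets \cite{Katok}. As in \cite{BF,BFL}, a gap is then certified by a positive height. We obtain positivity directly, without continuation in the coupling, by varying the phase. This step is in the spirit of the monotonic cocycles of Avila and Krikorian \cite{AK}.

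Section~\ref{sec:sections} constructs the invariant section and shows that positive height opens the gap. Section~\ref{sec:continuous} proves positivity in the continuous case. Section~\ref{sec:jumps} treats jumps by Denjoy's argument and gives the example of a collapsed gap. Section~\ref{sec:bounds} proves Theorem~\ref{thm:bounds}, and Section~\ref{sec:proofs} assembles Theorems~\ref{thm:continuous} and~\ref{thm:jumps}. The restriction on possible labels, which is standard, is checked in Appendix~\ref{app:labels}.

\section{Monotone invariant sections}\label{sec:sections}
The reflection $u_j\mapsto u_{-j}$ replaces $\alpha$ by $-\alpha$ and preserves $\Sigma$, $N$ and $L$. The gap $G_m$ at frequency $\alpha$ is therefore the gap $G_{-m}$ at frequency $-\alpha$. So it suffices to study $G_{-m}$ for $m\ge1$ and arbitrary irrational $\alpha$. From now on we fix
\begin{align}
 m\ge1,\qquad k=\lfloor m\alpha\rfloor .
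\end{align}

\subsection{Pr\"ufer angles}\label{subsec:prufer}
For $t,\vartheta\in\R$ put
\begin{align}
 A_t=\begin{pmatrix}-t&-1\\1&0\end{pmatrix},\qquad
 v(\vartheta)=\begin{pmatrix}\sin\pi\vartheta\\-\cos\pi\vartheta\end{pmatrix}.
\end{align}
A sequence solves $H_xu=Eu$ exactly when $(u_{j+1},u_j)^T=A_{f(x+j\alpha)-E}(u_j,u_{j-1})^T$ for all $j$. There is a unique continuous function $g_t(\vartheta)$ with $g_t(0)=\frac12$ and
\begin{align}\label{eq:g}
 A_tv(\vartheta)=r_t(\vartheta)\,v(g_t(\vartheta)),\qquad
 r_t(\vartheta)=\sqrt{(\cos\pi\vartheta-t\sin\pi\vartheta)^2+\sin^2\pi\vartheta}.
\end{align}
It satisfies $g_t(\vartheta+1)=g_t(\vartheta)+1$, and $(1+|t|)^{-1}\le r_t\le1+|t|$. Computing the determinant of $A_tv(\vartheta)$ and $A_{t'}v(\vartheta')$ in two ways gives the Wronskian identity
\begin{align}\label{eq:wronskian}
 r_t(\vartheta)r_{t'}(\vartheta')\sin\pi\bigl(g_{t'}(\vartheta')-g_t(\vartheta)\bigr)
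 =\sin\pi(\vartheta'-\vartheta)+(t'-t)\sin\pi\vartheta\,\sin\pi\vartheta' .
\end{align}
In particular,
\begin{align}\label{eq:derivatives}
 \partial_\vartheta g_t=r_t^{-2}>0,\qquad
 \partial_tg_t=\frac{\sin^2\pi\vartheta}{\pi r_t^2}\in\Bigl[0,\frac1\pi\Bigr].
\end{align}
Integer angles correspond to the Dirichlet condition $u_j=0$. There the potential has no effect:
\begin{align}\label{eq:dirichlet}
 g_t(n)=n+\tfrac12,\qquad r_t(n)=1\qquad(n\in\Z,\ t\in\R).
\end{align}

We recall Sturm oscillation in this notation. Given real numbers $V_j$, let $\vartheta_0=0$ and $\vartheta_{j+1}=g_{V_j-E}(\vartheta_j)$. For $n\ge2$, the angle $\vartheta_n$ is continuous and strictly decreasing in $E$, with limits $n-\frac12$ at $-\infty$ and $\frac12$ at $+\infty$. It is an integer exactly at the eigenvalues of the operator restricted to $\{1,\dots,n-1\}$. Hence $\vartheta_n=n-i$ at the $i$th lowest eigenvalue. For $V_j=f(x+j\alpha)$ and almost every $x$, it follows that
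\begin{align}\label{eq:rotation}
 \lim_{n\to\infty}\frac{\vartheta_n}{n}=1-N(E).
\end{align}
This holds for any initial angle, since two orbits stay a bounded distance apart.

\subsection{Construction of the section}
\begin{proposition}\label{prop:section}
There are an energy $E$ and a nondecreasing right-continuous function $\theta:\R\to\R$ such that, for all $x\in\R$,
\begin{gather}
 \theta(x+1)=\theta(x)+m,\qquad \theta(0-)\le0\le\theta(0),\label{eq:degree}\\
 \theta(x+\alpha)=g_{f(x)-E}(\theta(x))+k.\label{eq:invariance}
\end{gather}
Moreover, $N(E)=\{-m\alpha\}$ and $f(0)-2\le E\le f(1-)+2$.
\end{proposition}

\begin{proof}
\emph{1. The periodic Dirichlet problem.}
Take reduced fractions $p/q\to\alpha$ and put $l=mp-kq$. Then $l/q\to\{m\alpha\}\in(0,1)$, so $1\le l\le q-1$ for large $q$. Define a two-sided sequence by $\vartheta_0=0$ and $\vartheta_{j+1}=g_{f(jp/q)-E_q}(\vartheta_j)$, where $E_q$ is chosen so that $\vartheta_q=l$. The coefficients have period $q$, so $\vartheta_{j+q}=\vartheta_j+l$ for all $j$.

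The energy $E_q$ is the $(q-l)$th lowest eigenvalue of a matrix whose diagonal is a permutation of $f(1/q),\dots,f((q-1)/q)$ and whose off-diagonal part has norm at most $2$. Hence
\begin{align}\label{eq:energy-bound}
 |E_q-f(1-l/q)|\le2,
\end{align}
and $E_q$ stays bounded.

We now index the angles by phase instead of by site. Define $\Theta:\Z\to\R$ by
\begin{align}
 \Theta(jp+nq)=\vartheta_j+jk+nm,\qquad j,n\in\Z .
\end{align}
This is consistent, because replacing $(j,n)$ by $(j+q,n-p)$ changes the right side by $l+qk-pm=0$. We have
\begin{align}\label{eq:periodic-section}
 \Theta(0)=0,\qquad \Theta(i+q)=\Theta(i)+m,\qquad
 \Theta(i+p)=g_{f(i/q)-E_q}(\Theta(i))+k .
\end{align}

\smallskip\noindent\emph{2. Ordering.}
We claim that $\Theta$ is nondecreasing. First, for every $i$,
\begin{align}\label{eq:key}
 g_{f((i-1)/q)-E_q}(\Theta(i))\le g_{f(i/q)-E_q}(\Theta(i)).
\end{align}
If $q\nmid i$, this follows from $f((i-1)/q)\le f(i/q)$ and \eqref{eq:derivatives}. If $q\mid i$, then $\Theta(i)$ is an integer and the two sides are equal by \eqref{eq:dirichlet}.

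By \eqref{eq:periodic-section} and \eqref{eq:key}, the inequality $\Theta(i-1)\le\Theta(i)$ implies $\Theta(i+p-1)\le\Theta(i+p)$. The set of residues $i$ modulo $q$ for which it holds is thus invariant under adding $p$. This set is nonempty because $m>0$. Since $p$ and $q$ are coprime, it contains every residue.

\smallskip\noindent\emph{3. The limit.}
The functions $\theta_q(x)=\Theta(\lfloor qx\rfloor)$ are nondecreasing, vanish at $0$, and satisfy $\theta_q(x+1)=\theta_q(x)+m$. By Helly's theorem we can pass to a subsequence along which $E_q\to E$ and $\theta_q\to\theta$ at every continuity point of a nondecreasing right-continuous function $\theta$. This function satisfies \eqref{eq:degree}. By monotonicity, $\theta_q(x_q)\to\theta(x)$ whenever $x_q\to x$ and $\theta$ is continuous at $x$. Letting $q\to\infty$ in
\begin{align}
 \theta_q(x+p/q)=g_{f(\lfloor qx\rfloor/q)-E_q}(\theta_q(x))+k
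\end{align}
gives \eqref{eq:invariance} outside a countable set. Both sides of \eqref{eq:invariance} are right-continuous, so it holds everywhere.

Finally, $\theta(x+j\alpha)-jk$ is an orbit of Pr\"ufer angles, and it equals $j(m\alpha-k)+O(1)$. By \eqref{eq:rotation}, $N(E)=1-\{m\alpha\}=\{-m\alpha\}$. The bounds on $E$ follow from \eqref{eq:energy-bound}.
\end{proof}

Fix such a pair $(E,\theta)$, and write
\begin{gather}
 t(x)=f(x)-E,\qquad s(x)=\sin\pi\theta(x),\qquad d(x)=\theta(x)-\theta(x-),\\
 r(x)=r_{t(x)}(\theta(x)),\qquad R_j(x)=\prod_{i=0}^{j-1}r(x+i\alpha).
\end{gather}
The functions $t$, $|s|$, $d$ and $r$ have period one, and $\sum_{x\in[0,1)}d(x)\le m$. We shall use the following alternative repeatedly. If $x<y<x+1$, then
\begin{align}\label{eq:alternative}
 \begin{cases}
 t(x)\le t(y)&\text{if $(x,y]$ contains no integer},\\
 t(x)\ge t(y)\ \text{ and }\ \theta(x)\le nm\le\theta(y)&\text{if $(x,y]$ contains the integer $n$}.
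 \end{cases}
\end{align}

\begin{lemma}\label{lem:basic}
The function $\theta$ is strictly increasing. There are $c,\eps_0>0$ such that $r_{t(x)}(\vartheta)\ge c$ for all $x$ and all $\vartheta\in[\theta(x)-\eps_0,\theta(x)]$.
\end{lemma}

\begin{proof}
Let $x<y<x+1$ and $\theta(x)<\theta(y)$. Then $\theta(x+\alpha)<\theta(y+\alpha)$. In the first case of \eqref{eq:alternative} this follows from \eqref{eq:derivatives}. In the second it follows from
\begin{align}
 g_{t(x)}(\theta(x))\le nm+\tfrac12\le g_{t(y)}(\theta(y)),
\end{align}
where at least one inequality is strict. So if $\theta$ were constant on a short open interval $J$, it would be constant on each $J-j\alpha+n$ with $j\ge0$ and $n\in\Z$. These intervals cover $\R$, which contradicts $m\ge1$.

The lower bound on $r_t$ is clear wherever $t(x)$ is bounded. It remains to consider $x$ just below $1$ when $f(1-)=\infty$. Then $t(x)\ge0$, and $\vartheta$ lies in a short interval $(\theta(1-)-\eps,\theta(1-)]$. If $\theta(1-)\notin\Z$, use $r_t(\vartheta)\ge|\sin\pi\vartheta|$. If $\theta(1-)\in\Z$, then $\sin\pi\vartheta\cos\pi\vartheta\le0$, and \eqref{eq:g} gives $r_t(\vartheta)\ge1$.
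\end{proof}

\subsection{Positive height opens the gap}
\begin{definition}[Height of the section]
The height of $\theta$ is
\begin{align}
 h=\int_0^1\log r(x)\,dx\in(-\infty,+\infty].
\end{align}
\end{definition}

The next lemma is a form of the usual trapping argument for mode-locking; compare \cite{BJ}.

\begin{lemma}\label{lem:opening}
Let $\eps>0$ and $\sigma:\T\to(0,\infty)$ satisfy $r_{t(x)}(\vartheta)^{-2}\le\sigma(x)$ for all $x$ and all $\vartheta\in[\theta(x)-\eps,\theta(x)]$. Suppose that
\begin{align}
 w(x):=1+\sum_{j\ge1}\prod_{i=1}^j\sigma(x-i\alpha)\le S<\infty\qquad\text{for all }x,
\end{align}
and put $\eta=\pi\eps/S$. Then $(E,E+\eta)\subset G_{-m}$. If the bound on $r_{t(x)}^{-2}$ holds on $[\theta(x)-\eps,\theta(x)+\eps]$, then $(E-\eta,E+\eta)\subset G_{-m}$.
\end{lemma}

\begin{proof}
Note that $w(x+\alpha)=1+\sigma(x)w(x)$. Put $\phi=\theta-\eta w/\pi$, so that $\theta-\eps\le\phi\le\theta$. By \eqref{eq:derivatives} and \eqref{eq:invariance},
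\begin{align}
 g_{t(x)-\eta}(\phi(x))+k
 \ge\theta(x+\alpha)-\frac\eta\pi\sigma(x)w(x)-\frac\eta\pi=\phi(x+\alpha).
\end{align}
By induction, the orbit at energy $E+\eta$ that starts from $\phi(x)$ satisfies
\begin{align}
 \vartheta_j\ge\phi(x+j\alpha)-jk=j\{m\alpha\}+O(1).
\end{align}
Now \eqref{eq:rotation} gives $N(E+\eta)\le N(E)$, so $N$ is constant on $[E,E+\eta]$. For the last assertion, apply the same computation to $\theta+\eta w/\pi$ at energy $E-\eta$, with the inequalities reversed.
\end{proof}

\begin{proposition}\label{prop:opening}
If $h>0$, then $G_{-m}$ is open.
\end{proposition}

\begin{proof}
For $0<\eps\le\eps_0$ define
\begin{align}
 \sigma_\eps(x)=\max\Bigl\{\eps,\ \max_{\theta(x)-\eps\le\vartheta\le\theta(x)}r_{t(x)}(\vartheta)^{-2}\Bigr\}.
\end{align}
By Lemma~\ref{lem:basic}, $\log\sigma_\eps$ is bounded. It is continuous outside a countable set, hence Riemann integrable. As $\eps\downarrow0$ it decreases to $-2\log r$, so monotone convergence gives $\int_0^1\log\sigma_\eps\,dx<0$ for some $\eps$. The averages of a Riemann integrable function along an irrational rotation converge uniformly to its integral. The products $\prod_{i=1}^j\sigma_\eps(x-i\alpha)$ therefore decay exponentially, uniformly in $x$, and Lemma~\ref{lem:opening} applies.
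\end{proof}

\section{The continuous case}\label{sec:continuous}
In this section we prove that the height is positive when $f$ is continuous. For later use we also allow the hypothesis that $\theta$ is continuous. Let
\begin{align}
 z_i=\inf\{x:\theta(x)\ge i\},\qquad 0\le i\le m .
\end{align}
By \eqref{eq:degree} and Lemma~\ref{lem:basic}, $z_0=0$ and $z_m=1$.

\begin{proposition}\label{prop:continuous}
Suppose that $f$ is continuous on $[0,1)$, or that $\theta$ is continuous. If $f$ is nonconstant on one of the intervals $(z_i,z_{i+1})$, then $h>0$.
\end{proposition}

We compare the section with its translate by a small $\delta$. Lemma~\ref{lem:small-jumps} shows that the two are transverse, and Lemma~\ref{lem:height-formula} turns their Wronskian into an exact formula for $h$. In that formula the growth of $f$ contributes at least a multiple of $\delta$, while the negative terms contribute only $o(\delta)$. Write
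\begin{align}
 \ell_\delta(x)=\theta(x+\delta)-\theta(x).
\end{align}

\begin{lemma}\label{lem:small-jumps}
Suppose that $f$ is continuous on $[0,1)$, or that $\theta$ is continuous. There is $\gamma<1$ such that, for all small $\delta>0$,
\begin{align}\label{eq:transverse}
 0<\inf_x\ell_\delta(x)\le\sup_x\ell_\delta(x)\le\gamma .
\end{align}
Moreover, $z_0<z_1<\dots<z_m$, and $i<\theta<i+1$ on $(z_i,z_{i+1})$.
\end{lemma}

\begin{proof}
We first show that $d(x)<1$ for all $x$. We may assume that $f$ is continuous on $[0,1)$. For $x\notin\Z$, the same map $g_{t(x)}$ carries both $\theta(x-)$ and $\theta(x)$ forward. It is increasing and commutes with integer translations, so $d(x)\ge1$ if and only if $d(x+\alpha)\ge1$. An orbit meets $\Z$ at most once. A jump of size at least one would therefore persist along a whole forward or backward half-orbit. This is impossible, because the jumps in a period sum to at most $m$.

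Since the jumps are summable, $\sup d<1$. By compactness, $\limsup_{\delta\to0}\sup_x\ell_\delta(x)\le\sup d$, which gives the upper bound. For the lower bound, fix $n\ge2/\delta$. Every interval of length $\delta$ contains an interval $[i/n,(i+1)/n]$, and the increments of $\theta$ over these take finitely many positive values.

If $z_i=z_{i+1}$, then $\theta$ would jump by at least one there. The last assertion follows from strict monotonicity.
\end{proof}

\begin{lemma}[Height formula]\label{lem:height-formula}
If \eqref{eq:transverse} holds, then
\begin{align}\label{eq:height-formula}
 2h=\int_0^1\log\bigl(1+b_\delta(x)\bigr)\,dx,\qquad
 b_\delta(x)=\bigl(f(x+\delta)-f(x)\bigr)\frac{s(x)s(x+\delta)}{\sin\pi\ell_\delta(x)} .
\end{align}
\end{lemma}

\begin{proof}
By \eqref{eq:wronskian} and \eqref{eq:invariance},
\begin{align}
 r(x)\,r(x+\delta)\sin\pi\ell_\delta(x+\alpha)=\bigl(1+b_\delta(x)\bigr)\sin\pi\ell_\delta(x).
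\end{align}
The function $\log\sin\pi\ell_\delta$ is bounded and periodic by \eqref{eq:transverse}, and $\log r$ is bounded below. Take logarithms and integrate over a period. The two sine terms cancel.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:continuous}]
The constants in this proof do not depend on $\delta$.

\smallskip\noindent\emph{The negative part.}
Let $x\in[0,1)$. If $x+\delta\ge1$, then \eqref{eq:alternative} gives $f(x+\delta)\le f(x)$ and $\theta(x)\le m\le\theta(x+\delta)$. Since $\ell_\delta<1$, the latter implies $s(x)s(x+\delta)\le0$. Thus $b_\delta(x)\ge0$: the downward jump of $f$ contributes with the good sign.

If $x+\delta<1$, then $f(x+\delta)\ge f(x)$. So $b_\delta(x)<0$ requires $\theta(x)<i<\theta(x+\delta)$ for some $i\in\{1,\dots,m-1\}$, and then $x\in[z_i-\delta,z_i]$. In that case both $|s(x)|$ and $|s(x+\delta)|$ are at most $\pi\ell_\delta(x)$, while $\sin\pi\ell_\delta\ge c\,\ell_\delta$ by \eqref{eq:transverse}. Hence
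\begin{align}
 |b_\delta(x)|\le C\bigl(f(x+\delta)-f(x)\bigr)\ell_\delta(x).
\end{align}
Both factors on the right are bounded, because $0<z_i<1$. By hypothesis, one of them tends to zero uniformly as $\delta\to0$. The set of such $x$ has measure at most $m\delta$, so
\begin{align}\label{eq:negative}
 \int_{\{b_\delta<0\}}\log(1+b_\delta)\,dx=o(\delta).
\end{align}

\smallskip\noindent\emph{The positive part.}
Choose $x_1<x_2$ in one interval $(z_i,z_{i+1})$ with $f(x_1)<f(x_2)$. By Lemma~\ref{lem:small-jumps}, $s$ has constant sign and is bounded away from zero on a neighborhood of $[x_1,x_2]$, and $f$ is bounded there. For small $\delta$ and $x\in[x_1-\delta,x_2]$ we thus have $\log(1+b_\delta(x))\ge c\,(f(x+\delta)-f(x))$. Therefore
\begin{align}\label{eq:positive}
 \int_{x_1-\delta}^{x_2}\log(1+b_\delta)\,dx
 \ge c\int_{x_2}^{x_2+\delta}f\,dx-c\int_{x_1-\delta}^{x_1}f\,dx
 \ge c\,\delta\bigl(f(x_2)-f(x_1)\bigr).
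\end{align}
By \eqref{eq:height-formula}, \eqref{eq:negative} and \eqref{eq:positive}, $2h\ge c'\delta-o(\delta)$ with $c'>0$. This is positive for small $\delta$.
\end{proof}

\section{Discontinuous sampling functions}\label{sec:jumps}
In this section and the next, $f$ is bounded. Put $T=f(1-)-f(0)+2$, so that $|t(x)|\le T$ by Proposition~\ref{prop:section}. Choose $K=K(T)\ge1$ such that $2\log r_t(\vartheta)$ is $K$-Lipschitz in each variable for $|t|\le T$. Then $\log r$ has bounded variation on $\T$, with $\Var(\log r)\le K(m+T)$. The Denjoy--Koksma inequality \cite[Chapter~VI]{Herman} gives, for every continued-fraction denominator $q$ of $\alpha$,
\begin{align}\label{eq:DK}
 |\log R_q(x)-qh|\le K(m+T)\qquad\text{for all }x .
\end{align}

\subsection{A jump of the section forces positive height}
\begin{proposition}\label{prop:jump}
If $f$ is bounded and $\theta$ is discontinuous, then $h>0$.
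\end{proposition}

A jump of $\theta$ plays the role of a wandering interval in Denjoy's theorem. We need the following distortion bound.

\begin{lemma}\label{lem:distortion}
Let $x<y<x+1$ and put $\ell_j=\theta(y+j\alpha)-\theta(x+j\alpha)$. Then, for $j\ge0$,
\begin{align}\label{eq:distortion}
 \ell_j\ge\ell_0\,R_j(y)^{-2}\exp\Bigl(-2K\sum_{i=0}^{j-1}\ell_i\Bigr).
\end{align}
\end{lemma}

\begin{proof}
By iteration it suffices to treat $j=1$. In the first case of \eqref{eq:alternative},
\begin{align}
 \ell_1\ge g_{t(y)}(\theta(y))-g_{t(y)}(\theta(x))\ge\ell_0\,r(y)^{-2}e^{-K\ell_0}.
\end{align}
In the second case, \eqref{eq:dirichlet} shows that $g_{t(x)}$ and $g_{t(y)}$ have the same value at $nm$, and that both have derivative one there. Hence
\begin{align}
 \ell_1=\int_{\theta(x)}^{nm}r_{t(x)}^{-2}\,d\vartheta+\int_{nm}^{\theta(y)}r_{t(y)}^{-2}\,d\vartheta
 \ge\ell_0\,e^{-K\ell_0}.
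\end{align}
Since $r(y)^{-2}\le e^{K\ell_0}$ in this case, \eqref{eq:distortion} follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:jump}]
Let $d(y)>0$, and let $x\uparrow y$ in \eqref{eq:distortion}. The points $y+i\alpha$ are distinct modulo one, so $\sum_{i\ge0}d(y+i\alpha)\le m$ and
\begin{align}
 d(y+j\alpha)\ge d(y)\,R_j(y)^{-2}e^{-2Km}.
\end{align}
If $h\le0$, then \eqref{eq:DK} bounds $R_q(y)$ from above along all denominators $q$. Infinitely many of the jumps $d(y+q\alpha)$ then exceed a fixed positive number, which contradicts their summability.
\end{proof}

\subsection{A collapsed gap}
The following example uses the resonance familiar from the dimer model \cite{DWP}.

\begin{proposition}\label{prop:collapse}
Let $\alpha\in(0,\frac12)$ be irrational and let $f=\lambda\chi_{[1-2\alpha,1)}$. For a dense set of $\lambda\in(0,2)$, one of the gaps $G_m$ is collapsed.
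\end{proposition}

\begin{proof}
Write $\lambda=2\cos\pi\omega$ with $0<\omega<\frac12$. A site with phase in $[1-2\alpha,1-\alpha)$ is followed by one with phase in $[1-\alpha,1)$. So the sites of potential $\lambda$ form disjoint consecutive pairs, which have density $\alpha$. The other sites have density $1-2\alpha$.

At energy $\lambda$, a pair acts on angles by $g_0\circ g_0(\vartheta)=\vartheta+1$, and any other site acts by $g_{-\lambda}$. The matrix $A_{-\lambda}$ is elliptic with trace $2\cos\pi\omega$. After a change of angle variable commuting with integer translations, the two maps become the translations by $1$ and by $\omega$. By \eqref{eq:rotation},
\begin{align}\label{eq:dimer}
 1-N(\lambda)=\alpha+(1-2\alpha)\omega .
\end{align}

Now let $\eta>0$. By \eqref{eq:derivatives}, $g_{-\lambda-\eta}\le g_{-\lambda}$. Also $g_{-\eta}\circ g_{-\eta}<g_0\circ g_0$ everywhere, since two consecutive angles cannot both be integers. By periodicity, at energy $\lambda+\eta$ each pair advances the new angle by at most $1-c$, with $c=c(\eta)>0$. Hence $N(\lambda+\eta)\ge N(\lambda)+\alpha c$. In the same way, $N(\lambda-\eta)<N(\lambda)$. So $N$ takes the value $N(\lambda)$ only at $\lambda$. By \eqref{eq:dimer}, this value lies in $\Z+\alpha\Z$ for a dense set of $\lambda$.
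\end{proof}

\section{Lower bounds for heights and lengths}\label{sec:bounds}
\begin{proof}[Proof of Theorem~\ref{thm:bounds}]
We treat $G_{-m}$ with $m\ge1$. All constants depend only on $\kappa$ and $T$.

\smallskip\noindent\emph{1. The slope of the section.}
The first component of \eqref{eq:g} gives $r(x)|s(x+\alpha)|=|\cos\pi\theta(x)-t(x)s(x)|$. Put $c_0=1/(2(T+1))$. If $|s(x)|\le c_0$, the right side is at least $1-(T+1)c_0=\frac12$. Since $r\le T+1$, we conclude that
\begin{align}\label{eq:two-sites}
 \max\{|s(x)|,|s(x+\alpha)|\}\ge c_0\qquad\text{for all }x .
\end{align}
The monotone functions $f$ and $\theta$ are differentiable almost everywhere. Differentiating \eqref{eq:invariance} gives
\begin{align}\label{eq:chain}
 r(x)^2\,\theta'(x+\alpha)=\theta'(x)+\pi^{-1}s(x)^2f'(x)\qquad\text{for almost every }x .
\end{align}
Applying this twice and using \eqref{eq:two-sites}, we obtain
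\begin{align}\label{eq:slope}
 \theta'\ge c_1:=\frac{\kappa c_0^2}{\pi(T+1)^4}\qquad\text{almost everywhere}.
\end{align}

\smallskip\noindent\emph{2. The height.}
Since $\int_0^1\theta'\,dx\le m$, \eqref{eq:slope} shows that $\log\theta'$ is integrable. Taking logarithms in \eqref{eq:chain} and integrating gives the infinitesimal form of \eqref{eq:height-formula}:
\begin{align}
 2h=\int_0^1\log\Bigl(1+\frac{s^2f'}{\pi\theta'}\Bigr)\,dx .
\end{align}
The set $\{|s|\ge c_0\}$ has measure at least $\frac12$ by \eqref{eq:two-sites}, and the set $\{\theta'\le4m\}$ has measure at least $\frac34$. Restricting to their intersection yields
\begin{align}\label{eq:height-lower}
 h\ge\frac18\log\Bigl(1+\frac{\kappa c_0^2}{4\pi m}\Bigr)\ge\frac{c_2}{m}.
\end{align}
The $j$-step transfer matrix at phase $x$ has norm at least $R_j(x)$, so $L(E)\ge h$.

\smallskip\noindent\emph{3. The length.}
Let $q\ge C_1m^2$ be a continued-fraction denominator. If $C_1$ is large, \eqref{eq:DK} and \eqref{eq:height-lower} give $R_q\ge e$ everywhere.

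To control shorter products, apply Lemma~\ref{lem:distortion} with $x=y-1/(2q)$. We have $\|i\alpha\|_{\R/\Z}>1/(2q)$ for $0<i<q$. So the arcs $(x+i\alpha,y+i\alpha]$ with $0\le i<q$ are disjoint modulo one, and $\sum_{i<q}\ell_i\le m$. Also $\ell_j\le m$ for every $j$, and $\ell_0\ge c_1/(2q)$ by \eqref{eq:slope}. Hence
\begin{align}
 R_j(y)^{-2}\le\frac{2qm\,e^{2Km}}{c_1}\le C_2^m\,q,\qquad 0\le j\le q .
\end{align}

Take $\eps=1/(Kq)$ and $\sigma=e^{1/q}r^{-2}$. Then $r_{t(x)}(\vartheta)^{-2}\le\sigma(x)$ whenever $|\vartheta-\theta(x)|\le\eps$. A product of $\sigma$ over $q$ consecutive points of an orbit is at most $e^{-1}$, and a product over fewer points is at most $eC_2^mq$. Thus Lemma~\ref{lem:opening} applies in its two-sided form with $S=C_3^mq^2$. It shows that $E\in G_{-m}$ and
\begin{align}
 |G_{-m}|\ge\frac{2\pi}{KC_3^m\,q^3}.
\end{align}
Together with Step~2, this proves \eqref{eq:bounds}.
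\end{proof}

\section{Proof of Theorems~\ref{thm:continuous} and~\ref{thm:jumps}}\label{sec:proofs}
First observe that $\Sigma$ is a Cantor set whenever all $G_m$ are open. It has no isolated points because $N$ is continuous. If it contained an open interval $J$, then $N$ would be strictly increasing on $J$ and would take some value $\{m\alpha\}$ there. That gap would be collapsed.

\subsection{Proof of Theorem~\ref{thm:continuous}}
\begin{proof}
Let $m\ge1$. A continuous nonconstant $f$ is nonconstant on one of the finitely many intervals $(z_i,z_{i+1})$. Proposition~\ref{prop:continuous} gives $h>0$, and Proposition~\ref{prop:opening} opens $G_{-m}$. The same argument at frequency $-\alpha$ opens $G_m$. There are no other bounded gaps by Lemma~\ref{lem:labels}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:jumps}}
\begin{proof}
Let $m\ge1$ and suppose that $G_{-m}$ is collapsed. Then $h\le0$ by Proposition~\ref{prop:opening}, so $\theta$ is continuous by Proposition~\ref{prop:jump}. By Proposition~\ref{prop:continuous} and right-continuity, $f$ is constant on each of the $m$ intervals $[z_i,z_{i+1})$. It therefore takes at most $m$ values. Together with the same argument at frequency $-\alpha$, this proves (i).

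In this situation every discontinuity of $f$ is congruent modulo one to some $z_i$, and $\theta(z_i)=i$. So $s$ vanishes at every discontinuity. Suppose that $x$ and $x+n\alpha$ are two of them. The solution of $H_xu=Eu$ with $(u_0,u_{-1})^T=v(\theta(x))$ is nonzero and satisfies
\begin{align}
 |u_j|=R_j(x)\,|s(x+j\alpha)|,\qquad j\ge0 .
\end{align}
Thus $u_0=u_n=0$. Hence $n\ge2$, and $E$ is an eigenvalue of the restriction $D$ of $H_x$ to $\{1,\dots,n-1\}$. At frequency $-\alpha$, starting from $x+n\alpha$, we obtain the same matrix with the order of the sites reversed. Every collapsed label, of either sign, is therefore the value of $N$ at an eigenvalue of $D$. There are at most $n-1$ such values, which proves (ii). Part (iii) is Lemma~\ref{lem:labels}.
\end{proof}

\appendix
\section{The permitted labels}\label{app:labels}
We use the Gap Labeling Theorem in the following form \cite{BBG,DF}. For a continuous real sampling function on the Sturmian subshift of frequency $\alpha$, the integrated density of states takes values in $\Z+\alpha\Z$ outside the spectrum.

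\begin{lemma}\label{lem:labels}
Let $f:[0,1)\to\R$ be nondecreasing, with all discontinuities in $\Z+\alpha\Z$. Then every bounded component of $\R\setminus\Sigma$ is one of the $G_m$.
\end{lemma}

\begin{proof}
On a bounded gap we have $0<N<1$, so it suffices to show that $N(E)\in\Z+\alpha\Z$ for $E\notin\Sigma$. The Sturmian subshift is the circle with each point of the orbit $\alpha\Z$ split into a left and a right copy. If $f$ is bounded, its one-sided limits define a continuous function on this space, and the quoted theorem applies.

If $f$ is unbounded, put $f_M=\min\{f,M\}$ and write $\Sigma_M$, $N_M$ for the corresponding spectrum and integrated density of states. Let $\Delta$ be the hopping part of \eqref{eq:model}, let $z=f(0)-4$, and let $B$ be multiplication by $(f(x+j\alpha)-z)^{-1}$. Then $\|\Delta B\|\le\frac12$ and
\begin{align}
 (H_x-z)^{-1}=B(1+\Delta B)^{-1}.
\end{align}
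Replacing $f$ by $f_M$ changes $B$ by at most $(M-z)^{-1}$ in norm. The resolvents therefore converge in norm, uniformly in $x$, and $E\notin\Sigma_M$ for all $M\ge M_0$. The inequalities
\begin{align}
 N_M(E-|M-M'|)\le N_{M'}(E)\le N_M(E+|M-M'|)
\end{align}
show that $N_M(E)$ is locally constant on $[M_0,\infty)$, hence constant. Its value lies in $\Z+\alpha\Z$ by the bounded case. Finally, the rank inequality bounds $|N_M(E)-N(E)|$ by the measure of $\{f>M\}$, which tends to zero. So this value is $N(E)$.
\end{proof}

\end{document}
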